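\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,url,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]

\numberwithin{equation}{section}

\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\const}{const}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Convergence to Parker's solar wind]%
{Large data convergence\\
to Parker's solar wind\\
beyond the sonic horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Parker's transonic wind attracts every flow of finite
mass and energy for the three-dimensional polytropic Euler equations
outside a star, for $1<\gamma<3/2$. No smallness, symmetry, or
smoothness is assumed, and global dissipative solutions exist for all
such data. The proof combines a nonlinear form of the red-shift
estimate for black hole horizons with an exact solution constructed in
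the supersonic region.
\end{abstract}

\maketitle

We consider the long time behavior of a gas outside a star, in Parker's
model of the solar wind~\cite{p58,p60}. The gas occupies
$\Omega=\{x\in\mathbb R^3: r=|x|>R\}$ and obeys the Euler equations
\begin{equation}\label{e:euler}
\begin{gathered}
\partial_t\rho+\Div(\rho v)=0,\qquad
\partial_t(\rho v)+\Div(\rho v\otimes v)+\nabla p=-\rho\nabla\Phi,\\
p=\rho^\gamma/\gamma,\qquad \Phi=-\mu/r.
\end{gathered}
\end{equation}
The sound speed, enthalpy, and internal energy density are
$$
c=\rho^{(\gamma-1)/2},\qquad h={c^2\over\gamma-1},\qquad P={p\over\gamma-1}.
$$
The star is a reservoir of gas at rest, with density $\rho_*$ and
corresponding values $p_*,c_*,h_*$; see Section~1.1 for the boundary
condition on $\Gamma=\partial\Omega$. We assume throughout that
\begin{equation}\label{e:range}
1<\gamma<{3\over 2},\qquad
(\gamma-1){\mu\over R}<c_*^2<{\gamma+1\over 4}\,{\mu\over R}.
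\end{equation}
This is the range in which the polytropic wind leaves the star
subsonically and accelerates everywhere.

The reservoir can feed a continuum of steady radial outflows. Among
them are the breezes, which remain subsonic, and \emph{Parker's wind}
$(\bar\rho,\bar V)$, $\bar V=\bar v(r)x/r$, which passes smoothly through the
speed of sound; see Section~1.3. Let $v_\infty$ be its terminal speed and
$\dot M=4\pi r^2\bar\rho\bar v$ its mass loss rate. Parker singled out this
solution because its pressure vanishes at infinity. Whether the
time-dependent equations actually select it has been an open question.
We measure the distance to the wind by the relative energy
$$
\bar\eta={1\over 2}\rho|v-\bar V|^2+P(\rho)-P(\bar\rho)-P'(\bar\rho)(\rho-\bar\rho)\geq 0,
$$
and prove the following
\begin{theo}\label{t:main}
Fix $L>R$ and $0<\kappa<v_\infty$, and put
$\Omega_t=\{R<r<L+\kappa t\}$. There is a constant $C$ such that every
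dissipative solution of~\eqref{e:euler}, with finite initial mass $M^0$
and finite initial energy $E^0$, satisfies
\begin{equation}\label{e:main}
\esssup_{t>0}\int_{\Omega_t}\bar\eta\,dx
+\int_0^\infty\!\!\int_{\Omega_t}r^{1-2\gamma}\,\bar\eta\,dxdt
\leq C(1+M^0+E^0).
\end{equation}
Moreover, as $t\to+\infty$,
\begin{itemize}
\item $(\rho,\rho v)(t+\cdot,\cdot)\to(\bar\rho,\bar\rho\bar V)$ in
$L^1_{\loc}([0,\infty)\times\overline\Omega)$;
\item $(\rho,\rho v)(t,\cdot)\to(\bar\rho,\bar\rho\bar V)$ in $\mathcal D'(\Omega)$;
\item $\int_\Omega\rho\,dx=\dot Mt+O(\sqrt t)$, outside a null set of times.
\end{itemize}
\end{theo}
Dissipative solutions are defined in Section~1.1. They include all
finite mass weak solutions that satisfy the energy inequality and the
boundary condition, so shocks, vorticity, and vacuum are allowed.
Weak solutions of the Euler equations need not be unique~\cite{cdk};
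Theorem~\ref{t:main} shows that in this problem they all have the same
limit. It applies to arbitrary data, because of
\begin{theo}\label{t:existence}
For all initial data of finite mass and energy, \eqref{e:euler} has a
global dissipative solution.
\end{theo}

Our strategy comes from Dyatlov's proof~\cite{dy} of decay for linear
waves beyond the horizons of Kerr--de Sitter. Its first ingredient is
the red-shift estimate of Dafermos and Rodnianski~\cite{d-r}: a timelike
multiplier whose bulk term has a sign. It is observed in~\cite{dy} that
the flux of this multiplier also has the good sign on a timelike
Dirichlet boundary where it points into the domain. Now, the sonic sphere
of a transonic flow is a horizon for the acoustic metric~\cite{mon,un},
and the reservoir imposes a Dirichlet condition on the velocity
potential. In Section~1 we find that the material derivative of Parker's
wind is a red-shift multiplier on all of $\Omega$. Its energy has a
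nonlinear counterpart, the relative energy of C.~Dafermos~\cite{daf} and
DiPerna~\cite{dip}, and both signs persist for disturbances of any size.

The second ingredient in~\cite{dy} is to solve the equation separately
in the ends of the spacetime and to glue in the result. We need such a step
because the wind has infinite mass, so that a flow of finite mass is
infinitely far from it in relative energy. Beyond the sonic horizon $r$ is
a time function. Evolving in $r$, we construct in Section~2.1 a smooth
exact solution that joins the wind to vacuum and loses the red-shift
sign only by an amount integrable in time.

Several tools have been used elsewhere. Expansion gives the
relative energy a sign in the stability theory of rarefaction
waves~\cite{c-c,f-k}. Boundary conditions given by sets of admissible
states go back to Dubois and LeFloch~\cite{d-l}, and the sign of the
relative flux at a boundary is used in one dimension by Kang, Meng, Oh,
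and Vasseur~\cite{kmov}. The persistence of rarefaction in supersonic
radial flow without gravity was found by Cai, Chen, and
Wang~\cite{ccw}. Our notion of solution and the minimax proof of
Theorem~\ref{t:existence} adapt the work of Eiter and
Lasarzik~\cite{e-l} to an open boundary.

We do not treat the isothermal case $\gamma=1$, where the bulk term does
not control the density, or $\gamma\geq 3/2$, where $\bar v$ no longer
increases. Also, the solutions given by Theorem~\ref{t:existence} may
have a defect in the momentum equation; we do not claim that
distributional solutions exist for all data.

The stability of the wind was first examined at the linearized level by
Parker~\cite{p66}, Carovillano and King~\cite{c-k}, and
Jockers~\cite{j}. Velli~\cite{v} and Del Zanna, Velli, and
Londrillo~\cite{dvl} studied the instability of breezes and simulated the
response of a radial atmosphere to the outer pressure. Keto~\cite{k} gave
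a variational argument and radial examples suggesting that a wide range
of data become transonic. Shivamoggi~\cite{sh} considered nonlinear
radial isothermal perturbations near the sonic point. Among rigorous
results on smooth transonic flows, Weng and Xin~\cite{w-x} proved
structural stability for three-dimensional steady problems. Ohnawa and
Suzuki~\cite{o-s} recently proved asymptotic stability for small
perturbations in a quasi-one-dimensional nozzle of finite length.
We know of no published proof of convergence to Parker's wind for
large data, even in spherical symmetry.

\section{Parker's wind and the red-shift effect}

\subsection{Dissipative solutions}

Write $v_r=v\cdot x/r$. At a point of $\Gamma$, let $\mathcal B$ be the
set of states $(\rho,v)$ of one of the following types:
\begin{itemize}
\item[(a)] inflow from the reservoir:
$v=v_rx/r$, $0\leq v_r\leq c$, and $h+v_r^2/2=h_*$;
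\item[(b)] backflow at the reservoir pressure:
$v_r\leq 0$ and $\rho=\rho_*$;
\item[(c)] supersonic backflow:
$v_r\leq -c$, $h+v_r^2/2\geq h_*$, and $\rho v_r^2+p\geq p_*$.
\end{itemize}
The boundary condition is that the state on $\Gamma$ lies in
$\mathcal B$. Type (a) is the usual inlet condition, which fixes the
stagnation enthalpy and the flow direction but not the mass flux. The
other types allow large disturbances to push gas back into the star.
Type (c) contains each supersonic backflow whose pressure is at least
$p_*$, or would be so behind a standing shock, since such a shock
conserves $\rho v_r^2+p$ and decreases $h+v_r^2/2$.

Put $m=\rho v$, $U=(\rho,m)$, and
$$
E(U)=\int_\Omega {|m|^2\over 2\rho}+P(\rho)\,dx.
$$
The integrand is $0$ at $U=0$, and $+\infty$ if $\rho<0$ or $\rho=0$,
$m\neq 0$; it is convex and lower semicontinuous. For a vector field $V$,
write $\nabla V(\xi,\xi)=\sum \xi_i\xi_j\partial_iV_j$. For a test function
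$\varphi=(\psi,V)$ with values in $\mathbb R\times\mathbb R^3$, define
$$
\begin{gathered}
\langle U,\varphi\rangle=\int_\Omega\rho\psi+m\cdot V\,dx,\qquad
b(\varphi)=\int_\Gamma\sigma(\psi,V)\,dS,\\
a(U,\varphi)=\int_\Omega m\cdot\nabla\psi+\rho\nabla V(v,v)+p\Div V
+(m-\rho V)\cdot\nabla\Phi\,dx,\\
\sigma(\psi,V)=\sup_{(\rho,v)\in\mathcal B}
\Big[\rho v_r\Big({|v|^2\over 2}+h-\psi-v\cdot V\Big)-pV_r\Big].
\end{gathered}
$$
With $H=\psi+|V|^2/2$, the last bracket is
$\rho v_r(|v-V|^2/2+h-H)-pV_r$. It is bounded above on states of types (a)
and (b). On type (c) we have $p\leq\rho|v_r|c$, so it is at most
$\rho|v_r|(H+c|V|-h-|v-V|^2/2)$, which is nonpositive outside a bounded
set of states. Hence $\sigma$ is finite and convex, and therefore
continuous.

Let $k(V)$ be the least $k\geq 0$ such that
$\nabla V(\xi,\xi)\geq -k|\xi|^2/2$ on $\Omega$ for all $\xi$. Since
$3(\gamma-1)<2$, we also have
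\begin{equation}\label{e:k}
(\gamma-1)\Div V\geq -k(V).
\end{equation}
We say that $f'\leq g$ with initial value $f^0$ if
$-\int\theta'f\,dt-\theta(0)f^0\leq\int\theta g\,dt$ for all nonnegative
$\theta\in C^1_c([0,\infty))$. Gronwall's lemma holds for such
inequalities at almost every time, as one sees by inserting the
integrating factor into $\theta$.

A \emph{dissipative solution} with data $U^0$ is a measurable function
$U$ on $(0,\infty)\times\Omega$, together with a function
$\mathcal E(t)\geq E(U(t))$, such that $\mathcal E$ and $\int\rho\,dx$
belong to $L^\infty_{\loc}([0,\infty))$ and
\begin{equation}\label{e:def}
\big(\mathcal E-\langle U,\varphi\rangle\big)'
+\langle U,\partial_t\varphi\rangle+a(U,\varphi)
\leq b(\varphi)+k(V)\big(\mathcal E-E(U)\big),
\end{equation}
with initial value $E(U^0)-\langle U^0,\varphi(0)\rangle$, for every
$\varphi\in C^1([0,\infty)\times\overline\Omega)$ vanishing for large $r$.
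We write $E^0=E(U^0)$ and $M^0=\int\rho^0\,dx$.

To see where~\eqref{e:def} comes from, consider a weak solution whose
boundary fluxes are those of states in $\mathcal B$ and which satisfies
the energy inequality
$$
E(U)'\leq-\int_\Omega m\cdot\nabla\Phi\,dx
+\int_\Gamma\rho v_r\Big({|v|^2\over 2}+h\Big)\,dS.
$$
Subtracting the equations~\eqref{e:euler} tested against $\psi$ and $V$,
we get~\eqref{e:def} with $\mathcal E=E(U)$. In the opposite direction,
a dissipative solution satisfies the mass equation exactly, and the
momentum equation up to an error bounded by $\mathcal E-E(U)$:
\begin{prop}\label{l:tests}
The inequality~\eqref{e:def} holds for every $C^1$ function $\varphi$
that is bounded, with its first derivatives, on bounded time intervals.
If in addition $\varphi$ is independent of $t$ and vanishes near
$\Gamma$, then $\langle U,\varphi\rangle$ is locally Lipschitz, starts at
$\langle U^0,\varphi\rangle$, and
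\begin{equation}\label{e:weak}
\Big|\langle U,\varphi\rangle'-a(U,\varphi)+\int_\Omega m\cdot\nabla\Phi\,dx\Big|
\leq 2\|\nabla V\|_{L^\infty}\big(\mathcal E-E(U)\big).
\end{equation}
\end{prop}
\begin{proof}
Apply~\eqref{e:def} to $\chi(r/n)\varphi$, where $0\leq\chi\leq 1$ is a
compactly supported cutoff equal to 1 near 0. The functions
$\rho,|m|,\rho|v|^2,p$ are bounded in $L^1(\Omega)$ locally in time, and
$k(\chi(r/n)V)\leq k(V)+O(1/n)$. We can thus let $n\to\infty$. For the
second statement, apply~\eqref{e:def} to $\pm s\varphi$, note that
$b(\pm s\varphi)=b(0)$, divide by $s$, and let $s\to+\infty$.
\end{proof}
In particular, after a change on a null set of times, $U$ is continuous
in $t$ with values in $\mathcal D'(\Omega)$. We always use this
representative.

\subsection{Energy estimates}

Given $H\in\mathbb R$ and $V\in\mathbb R^3$, let $\tilde\rho$ be the
density with enthalpy $\max(H,0)$, and let $\tilde p,\tilde c$ be its
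pressure and sound speed. Then $\tilde p$ is a $C^1$ function of $H$, with
derivative $\tilde\rho$. Put
$$
w=v-V,\qquad Q=P(\rho)-H\rho+\tilde p,\qquad
\eta={1\over 2}\rho|w|^2+Q.
$$
Since $P'=h$ and $\rho h=P+p$, we have $Q\geq 0$, with equality only for
$\rho=\tilde\rho$. If $(H,V)$ is the state of Parker's wind, then
$\eta=\bar\eta$. The radial flux of $\eta$ is
\begin{equation}\label{e:flux}
q=\rho v_r\Big({|w|^2\over 2}+h-H\Big)-(p-\tilde p)V_r
=v_r\eta+(p-\tilde p)w_r,
\end{equation}
and
\begin{equation}\label{e:sigma}
\sigma(H-|V|^2/2,V)+\tilde pV_r=\sup_{\mathcal B}q.
\end{equation}
The following is a nonlinear version of the Dirichlet flux inequality
of~\cite[Proposition~1.2]{dy}.
\begin{prop}\label{l:flux}
If $H>0$ and $(\tilde\rho,V)$ is of type \textup{(a)}, then $q\leq 0$ on
$\mathcal B$.
\end{prop}
\begin{proof}
Put $j=\rho v_r$. Using $H=h_*-V_r^2/2$, we find
$$
q=j\Big({|v|^2\over 2}+h-h_*\Big)-V_rG,\qquad
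G=jv_r+p-\tilde p-V_rj.
$$
For states of types (b) and (c), the first term is nonpositive, and
$G\geq p_*-\tilde p\geq 0$.

For type (a), the first term vanishes. These states form a curve
parametrized by $v_r$, which runs from $0$ to the sonic value. Along this
curve $dh=-v_r\,dv_r$, so
$$
dp=-j\,dv_r,\qquad dj=\rho(1-v_r^2/c^2)\,dv_r,\qquad
dG=(v_r-V_r)\,dj.
$$
Thus $j$ is increasing, and $G$ is smallest at $v_r=V_r$, where it is zero.
\end{proof}

By a \emph{comparison flow} we mean a $C^1$ solution $(H,V)$ on
$[0,\infty)\times\overline\Omega$ of
\begin{equation}\label{e:comparison}
\begin{gathered}
(\partial_t+V\cdot\nabla)H+(\gamma-1)H\Div V=0,\\
(\partial_t+V\cdot\nabla)V+\nabla H+\nabla\Phi=0,
\end{gathered}
\end{equation}
such that $H\geq 0$ and the state on $\Gamma$ is of type (a). We also
require that, on each bounded time interval, $H,V$ and their first
derivatives are bounded and $H$ vanishes for large $r$. Where $H>0$, the
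system~\eqref{e:comparison} is equivalent to~\eqref{e:euler}.
\begin{prop}\label{l:relative}
For a dissipative solution and a comparison flow, put
$$
F=\mathcal E-E(U)+\int_\Omega\eta\,dx,\qquad
K=\rho\nabla V(w,w)+(\gamma-1)Q\Div V.
$$
Then, with initial value $F^0=\int\eta|_{t=0}\,dx$,
\begin{equation}\label{e:relative}
F'+\int_\Omega K\,dx\leq k(V)\big(\mathcal E-E(U)\big).
\end{equation}
\end{prop}
\begin{proof}
We use~\eqref{e:def} with $\psi=H-|V|^2/2$, so that
$F=\mathcal E-\langle U,\varphi\rangle+\int\tilde p\,dx$. The integrand of
$\langle U,\partial_t\varphi\rangle+a(U,\varphi)$ is
$$
\rho\big[(\partial_t+v\cdot\nabla)H+w\cdot(\partial_t+v\cdot\nabla)V
+w\cdot\nabla\Phi\big]+p\Div V.
$$
By~\eqref{e:comparison}, it equals
$$
\rho\nabla V(w,w)+\big(p-(\gamma-1)H\rho\big)\Div V
=K-(\gamma-1)\tilde p\Div V.
$$
Next, $(\gamma-1)H\tilde\rho=\gamma\tilde p$ gives
$\partial_t\tilde p+\Div(\tilde pV)=-(\gamma-1)\tilde p\Div V$, and so
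$$
{d\over dt}\int_\Omega\tilde p\,dx
=\int_\Gamma\tilde pV_r\,dS-(\gamma-1)\int_\Omega\tilde p\Div V\,dx.
$$
Add this to~\eqref{e:def}. The resulting boundary term is the integral
of~\eqref{e:sigma}, which is nonpositive by Proposition~\ref{l:flux}.
\end{proof}
\noindent\textbf{Remark.} By~\eqref{e:k} we have
\begin{equation}\label{e:K-lower}
K\geq -k(V)\eta.
\end{equation}
Thus $F'\leq k(V)F$. In particular, a dissipative solution coincides
with any comparison flow that has the same data.

\subsection{Red-shift effect}

We first recall the construction of the wind. Put
$$
B=h_*-{\mu\over R},\qquad
r_s={(5-3\gamma)\mu\over 4(\gamma-1)B},\qquad v_\infty=\sqrt{2B}.
$$
The bounds on $c_*$ in~\eqref{e:range} say exactly that $B>0$ and $R<r_s$.
\begin{prop}\label{l:wind}
There are smooth positive functions $\bar\rho(r),\bar v(r)$ on
$(0,\infty)$ with
$$
r^2\bar\rho\bar v=\const,\qquad {\bar v^2\over 2}+\bar h-{\mu\over r}=B,
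$$
such that $\bar v-\bar c$ has the sign of $r-r_s$ and $\bar v'>0$.
As $r\to\infty$, we have $\bar v\to v_\infty$ and $\bar c\to 0$, and
$r^{2\gamma-1}\bar v'$ has a positive limit.
\end{prop}
\begin{proof}
By scaling we may take $r_s=1$ and $\mu=2$. We look for a solution with
$r^2\bar\rho\bar v=1$. In terms of the Mach number $M=\bar v/\bar c$ and
$\vartheta=2(\gamma-1)/(\gamma+1)$, we have
$\bar c^2=(Mr^2)^{-\vartheta}$, and Bernoulli's law reads
$$
f_1(M):=M^{-\vartheta}\Big({M^2\over 2}+{1\over\gamma-1}\Big)
=r^{2\vartheta}\Big(B+{2\over r}\Big)=:f_2(r).
$$
Both functions tend to $+\infty$ at $0$ and at $\infty$, and
$$
f_1'={2\over\gamma+1}M^{-\vartheta-1}(M^2-1),\qquad
f_2'={2(5-3\gamma)\over\gamma+1}r^{2\vartheta-2}(r-1).
$$
So each has a single critical point, a nondegenerate minimum at $1$, and
$f_1(1)=f_2(1)$. The signed square roots of $f_i-f_i(1)$ are then
increasing diffeomorphisms $(0,\infty)\to\mathbb R$. Equating them defines
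a smooth increasing function $M(r)$ with $M(1)=1$ and
$M'(1)^2=(5-3\gamma)/2$. Consequently
$$
\bar v'(1)={2\over\gamma+1}\Big(\sqrt{5-3\gamma\over 2}-(\gamma-1)\Big),
$$
which is positive for $\gamma<3/2$.

Differentiating the two conservation laws gives
\begin{equation}\label{e:ode}
(\bar v^2-\bar c^2){\bar v'\over\bar v}={2\bar c^2\over r}-{\mu\over r^2}.
\end{equation}
If $\bar v'(r)=0$, then $\bar c^2=1/r$, so that $\bar v=r^n$ with
$n=(3-2\gamma)/(\gamma-1)>0$. Bernoulli's law becomes
$r^{2n}/2+n/r=1/2+n$, whose only solution is $r=1$. Hence $\bar v'>0$
everywhere. It follows that $\bar\rho=O(r^{-2})$ at infinity, so
$\bar c\to 0$, $\bar v\to v_\infty$, and $r^{2\gamma-2}\bar c^2$ has a
positive limit. The last claim follows from~\eqref{e:ode}, as
$2\gamma-1<2$.
\end{proof}
The state of the wind on $\Gamma$ is of type (a). Its red-shift property
is
\begin{prop}\label{l:red-shift}
There is $\nu>0$ such that, at every point of $\Omega$ where
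$\nabla V=\nabla\bar V$, and for all states $(\rho,v)$,
$$
K\geq\nu r^{1-2\gamma}\eta.
$$
\end{prop}
\begin{proof}
The matrix $\nabla\bar V$ is symmetric, with eigenvalues
$\bar v',\bar v/r,\bar v/r$. By Proposition~\ref{l:wind}, these are
bounded below on $\Omega$ by a positive multiple of $r^{1-2\gamma}$. It
remains to use $Q\geq 0$ and $\gamma>1$.
\end{proof}
\noindent\textbf{Remark.} Small irrotational perturbations
$w=\nabla\phi$ of the wind solve the wave equation of the acoustic metric
$$
{\bar\rho\over\bar c}\big(\bar c^2dt^2-|dx-\bar V\,dt|^2\big).
$$
For this metric $\Gamma$ is timelike, $\{r=r_s\}$ is a horizon, and the
larger spheres are spacelike, as near the cosmological horizon
in~\cite{dy}. The field $X=\partial_t+\bar V\cdot\nabla$ is stationary and
timelike, with $Xr>0$. The quadratic part of $\bar\eta$ is
$\bar\rho(\bar c^{-2}(X\phi)^2+|\nabla\phi|^2)/2$, the energy density of
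the multiplier $X$. Proposition~\ref{l:red-shift} is the counterpart of
the definiteness of the bulk term in~\cite[Proposition~1.6]{dy}. Here it
holds on the whole domain, so no resolvent estimate is needed.

\section{Proof of convergence}

Parker's wind is not a comparison flow, because its enthalpy does not
vanish for large $r$. We therefore modify it far beyond the sonic horizon.

\subsection{The supersonic region}

\begin{prop}\label{l:parametrix}
Let $L>R$ and $0<\kappa<v_\infty$. There is a comparison flow $(H,V)$
that equals $(\bar h,\bar V)$ for $r\leq L+\kappa t$ and satisfies
$$
k(V(t))\leq C(1+t)^{-2}.
$$
\end{prop}
\begin{proof}
Put $\beta=(\gamma-1)/2$. We look for $V=u(t,r)x/r$ and
$H=c(t,r)^2/(2\beta)$; within this proof, $c$ is the sound speed of the
comparison flow. The equations~\eqref{e:comparison} follow from
\begin{equation}\label{e:radial}
\begin{gathered}
\partial_tc+u\partial_rc+\beta c(\partial_ru+2u/r)=0,\\
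\partial_tu+u\partial_ru+\beta^{-1}c\,\partial_rc+\mu/r^2=0.
\end{gathered}
\end{equation}
In terms of the Riemann invariants $z_\pm=u\pm c/\beta$, and for $u>|c|$,
this system is
\begin{equation}\label{e:diagonal}
\begin{gathered}
\partial_rz_\pm+\Lambda_\pm\partial_tz_\pm=S_\pm,\\
\Lambda_\pm={1\over u\pm c},\qquad
S_\pm=-\Lambda_\pm\Big({\mu\over r^2}\pm{2uc\over r}\Big).
\end{gathered}
\end{equation}
We regard $r$ as the evolution variable. The coefficients are smooth
functions of $(r,z_+,z_-)$, including at the vacuum $z_+=z_-$.

Choose $\delta>0$ so small that on the square
$D=\{|z_\pm-v_\infty|\leq\delta\}$,
$$
\kappa\leq u-|c|,\qquad u+|c|\leq 2v_\infty,\qquad c^2\leq\beta u^2.
$$
Using $u=(z_++z_-)/2$ and $c=\beta(z_+-z_-)/2$, we compute
\begin{equation}\label{e:signs}
\begin{gathered}
{\partial\Lambda_\pm\over\partial z_\pm}=-{1+\beta\over 2}\Lambda_\pm^2,\qquad
{\partial\Lambda_\pm\over\partial z_\mp}=-{1-\beta\over 2}\Lambda_\pm^2,\\
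{\partial S_\pm\over\partial z_\mp}
=\Lambda_\pm^2\Big({\beta u^2-c^2\over r}+{(1-\beta)\mu\over 2r^2}\Big)\geq 0
\quad\text{on }D.
\end{gathered}
\end{equation}

The system~\eqref{e:diagonal} has two solutions independent of $t$ that
we will connect. One is the wind $\bar z_\pm(r)$. The other is the vacuum
flow
$$
z_+=z_-=u_\circ(r)
=\Big(\bar z_+(R_1)^2-{2\mu\over R_1}+{2\mu\over r}\Big)^{1/2}.
$$
By Proposition~\ref{l:wind}, we can fix $R_1\geq L$ so large that
$\bar z_\pm$ and $u_\circ$ are within $\delta/2$ of $v_\infty$ for all
$r\geq R_1$. Take a smooth nonincreasing function $\theta(t)$, equal to
$1$ for $t\leq -1$ and to $0$ for $t\geq 0$, and prescribe
$$
z_\pm(t,R_1)=\theta(t)u_\circ(R_1)+(1-\theta(t))\bar z_\pm(R_1),
\quad t\in\mathbb R.
$$
Since $u_\circ(R_1)=\bar z_+(R_1)>\bar z_-(R_1)$, both functions are
nonincreasing in $t$, and $c\geq 0$ at $r=R_1$.

The system~\eqref{e:diagonal} is diagonal, hence symmetric hyperbolic.
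By the standard local theory~\cite[Chapter~2]{maj}, it has a unique
smooth solution for $r$ close to $R_1$. This solution can be continued as
long as it stays in a compact subset of the interior of $D$ and its first
derivatives stay bounded. As
$1/(2v_\infty)\leq\Lambda_\pm\leq 1/\kappa$, finite speed of propagation
gives, wherever the solution is defined,
\begin{equation}\label{e:ends}
\begin{aligned}
z_\pm&=\bar z_\pm&&\text{for }R_1\leq r\leq R_1+\kappa t,\\
z_\pm&=u_\circ&&\text{for }r\geq R_1+2v_\infty(t+1).
\end{aligned}
\end{equation}

To show that the solution is global, put $y_\pm=-\partial_tz_\pm$.
Differentiating~\eqref{e:diagonal} in $t$, we get
$$
\begin{aligned}
(\partial_r+\Lambda_\pm\partial_t)y_\pm
={}&-{\Lambda_\pm^2\over 2}\big((1+\beta)y_\pm+(1-\beta)y_\mp\big)y_\pm\\
&+{\partial S_\pm\over\partial z_\pm}y_\pm
+{\partial S_\pm\over\partial z_\mp}y_\mp.
\end{aligned}
$$
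On a compact $r$-interval of existence, view this as a linear system with
bounded coefficients, counting the quadratic term as a multiple of
$y_\pm$. Its off-diagonal coefficients are nonnegative
by~\eqref{e:signs}, and $y_\pm\geq 0$ at $r=R_1$. Integrate along
characteristics, using the diagonal terms as integrating factors. Picard
iteration for the resulting integral equations preserves nonnegativity,
so
\begin{equation}\label{e:monotone}
y_\pm\geq 0.
\end{equation}
The quadratic term is therefore nonpositive, and $\sup_t y_\pm$ grows at
most exponentially in $r$. Next, \eqref{e:ends} and~\eqref{e:monotone}
imply $\bar z_\pm\leq z_\pm\leq u_\circ$, so the solution stays within
$\delta/2$ of the center of $D$. The derivatives $\partial_rz_\pm$ are
then controlled by~\eqref{e:diagonal}. Hence the solution exists for all
$r\geq R_1$.

The first equation in~\eqref{e:radial} is a linear homogeneous transport
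equation for $c$ with $u>0$, so $c\geq 0$ everywhere. For $t\geq 0$,
extend the solution to $R\leq r\leq R_1$ by the wind.
By~\eqref{e:ends}, the result is a smooth comparison flow, equal to the
wind for $r\leq R_1+\kappa t$.

It remains to bound $k(V)$. The eigenvalues of $\nabla V$ are
$\partial_ru$ and $u/r>0$. For $r\leq R_1+\kappa t$ we have
$\partial_ru=\bar v'>0$. For $r\geq R_1+\kappa t$,
\eqref{e:diagonal} and~\eqref{e:monotone} give
$$
\partial_ru\geq{S_++S_-\over 2}
={u\over u^2-c^2}\Big({2c^2\over r}-{\mu\over r^2}\Big)
\geq-{C\over(R_1+\kappa t)^2}.\qedhere
$$
\end{proof}

\subsection{General solutions}

We now prove Theorem~\ref{t:main}. Apply Proposition~\ref{l:relative}
with the comparison flow of Proposition~\ref{l:parametrix}. On
$\Omega_t$ we have $\eta=\bar\eta$ and use
Proposition~\ref{l:red-shift}; outside $\Omega_t$ we
use~\eqref{e:K-lower}. This gives
$$
F'+\nu\int_{\Omega_t}r^{1-2\gamma}\bar\eta\,dx\leq k(V)F
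\leq{C\over(1+t)^2}F.
$$
Since $\eta\leq\rho|v|^2+\rho|V|^2+P(\rho)+\tilde p$, we have
$F^0\leq C(1+M^0+E^0)$. The function $(1+t)^{-2}$ is integrable, so
Gronwall's lemma yields
\begin{equation}\label{e:final}
\esssup_{t>0}F+\nu\int_0^\infty\!\!\int_{\Omega_t}r^{1-2\gamma}\bar\eta\,dxdt
\leq C(1+M^0+E^0).
\end{equation}
This proves~\eqref{e:main}, and also shows that $\mathcal E-E(U)$ is
bounded.

For the remaining statements, constants may depend on the solution. Put
$\bar U=(\bar\rho,\bar\rho\bar V)$ and $\Omega_0=\{R<r<L\}$. On
$\Omega_0$ the density $\bar\rho$ is bounded above and below, so
$$
|\rho-\bar\rho|\leq C(\bar\eta^{1/2}+\bar\eta),\qquad
\rho|v-\bar V|\leq(2\rho\bar\eta)^{1/2}\leq C(\bar\eta^{1/2}+\bar\eta).
$$
By~\eqref{e:main}, $\int_{\Omega_0}\bar\eta\,dx$ is bounded and
integrable in time. Therefore
\begin{equation}\label{e:L1}
\int_0^\infty\|U(t)-\bar U\|_{L^1(\Omega_0)}^2\,dt<\infty.
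\end{equation}
As $L$ is arbitrary, the convergence in $L^1_{\loc}$ follows.

Next, let $\varphi\in C_c^\infty(\Omega)$, and take $L$ so large that
$\varphi$ is supported in $\Omega_0$. By~\eqref{e:weak}
and~\eqref{e:final}, the function $\langle U(t)-\bar U,\varphi\rangle$ is
uniformly Lipschitz on $[0,\infty)$. It is square integrable
by~\eqref{e:L1}, so it tends to zero.

Finally, let $\chi(r)$ be smooth, equal to $0$ near $\Gamma$ and to $1$
for $r\geq L$. Using~\eqref{e:weak} with $\varphi=(\chi,0)$, then
\eqref{e:L1} and the Cauchy--Schwarz inequality, we get
$$
\int_\Omega\rho\chi\,dx
=\int_\Omega\rho^0\chi\,dx+\int_0^t\!\!\int_\Omega m\cdot\nabla\chi\,dxdt'
=\dot Mt+O(1+\sqrt t).
$$
The integral of $\rho(1-\chi)$ is essentially bounded
by~\eqref{e:main}. This completes the proof of Theorem~\ref{t:main}.

\section{Existence of solutions}

\subsection{One time step}

Proposition~\ref{l:flux} says that $\mathcal B$ is small enough for the
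boundary to dissipate relative energy. For existence we need to know that
it is not too small.
\begin{prop}\label{l:maximal}
For all $H\in\mathbb R$ and $V\in\mathbb R^3$, some state in
$\mathcal B$ has $q\geq 0$.
\end{prop}
\begin{proof}
We use the second formula in~\eqref{e:flux}. If
$(p_*-\tilde p)V_r\leq 0$, the state $(\rho_*,0)$ works. Two cases remain.

Suppose that $\tilde p<p_*$ and $V_r>0$. Follow the curve of states of
type (a), starting from $(\rho_*,0)$, where $(p-\tilde p)w_r<0$. If this
product vanishes somewhere on the curve, then $q=v_r\eta\geq 0$ there.
Otherwise, take the sonic endpoint, at which $v_r=c$ and $p>\tilde p$.
For $\tilde\rho<s<\rho$ we have $p'(s)\leq c^2$ and
$h(s)-h(\tilde\rho)\geq(p(s)-\tilde p)/\rho$. Hence
$$
Q\geq\int_{\tilde\rho}^\rho\big(h(s)-h(\tilde\rho)\big)\,ds
\geq{(p-\tilde p)^2\over 2\rho c^2}.
$$
It follows that $c\eta\geq|p-\tilde p|\,|w_r|$, and so $q\geq 0$.

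Now suppose that $\tilde p>p_*$ and $V_r<0$; in particular $H>0$. If
$V_r+\tilde c\leq 0$, then $(\tilde\rho,V)$ is of type (c), and it has
$q=0$. Otherwise, consider the rarefaction curve
$$
v=V+{2(c-\tilde c)\over\gamma-1}\,{x\over r},\qquad\rho\leq\tilde\rho.
$$
Decrease $\rho$ from $\tilde\rho$ until either $\rho=\rho_*$ or
$\lambda:=v_r+c=0$. The state reached is of type (b) or (c). Along the
curve, $\lambda$ decreases, $dv_r=c\,d\rho/\rho$, and
$$
d\eta=\Big({w_r^2\over 2}+cw_r+h-H\Big)d\rho,\qquad dq=\lambda\,d\eta.
$$
Since $q=\eta=0$ at the starting point, integration by parts gives
$q=\lambda\eta+\int\eta\,|d\lambda|\geq 0$ at the endpoint.
\end{proof}

Put $\ell=2\gamma/(\gamma+1)$ and
$\mathcal X=L^\gamma(\Omega)\times L^\ell(\Omega;\mathbb R^3)$. By
H\"older's inequality, and since $\nabla\Phi\in L^{\ell'}(\Omega)$,
\begin{equation}\label{e:coercive}
\|U\|_{\mathcal X}+\int_\Omega|m\cdot\nabla\Phi|\,dx\leq C(1+E(U)).
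\end{equation}
The sublevel sets of $E$ are thus convex and weakly compact in
$\mathcal X$. For a compactly supported test function $\varphi$, consider
\begin{equation}\label{e:convex}
U\mapsto a(U,\varphi)+k(V)E(U).
\end{equation}
By~\eqref{e:k}, this is the sum of a continuous linear functional and the
integral of a nonnegative, convex, lower semicontinuous function of
$(\rho,m)$. It is therefore convex and weakly lower semicontinuous on the
sublevel sets of $E$.

For $0<\tau\leq 1/4$, let $\mathcal T_\tau$ be the convex set of
$\varphi\in C^1(\overline\Omega)$ that vanish for $r\geq 1/\tau$ and
satisfy $|\varphi|+|\nabla\varphi|\leq\tau^{-1/2}$.
\begin{prop}\label{l:step}
If $E(U^-)<\infty$, then there is $U\in\mathcal X$ with $E(U)<\infty$ such
that for all $\varphi\in\mathcal T_\tau$,
$$
J(U,\varphi):=E(U)-E(U^-)-\langle U-U^-,\varphi\rangle
+\tau\big(a(U,\varphi)-b(\varphi)\big)\leq 0.
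$$
\end{prop}
\begin{proof}
For $\varphi=(\psi,V)\in\mathcal T_\tau$, put $H=\psi+|V|^2/2$ and
$U_\varphi=(\tilde\rho,\tilde\rho V)$. Since $\eta\geq 0$, the function
$U_\varphi$ minimizes $E(U)-\langle U,\varphi\rangle$. Also,
$$
a(U_\varphi,\varphi)
=\int_\Omega\tilde\rho V\cdot\nabla H+\tilde p\Div V\,dx
=-\int_\Gamma\tilde pV_r\,dS\leq b(\varphi),
$$
by~\eqref{e:sigma} and Proposition~\ref{l:maximal}. Thus
$J(U_\varphi,\varphi)\leq 0$.

All the $U_\varphi$ lie in one sublevel set $\mathcal A$ of $E$. The
function $J$ is concave in $\varphi$, because $\sigma$ is convex. It is
convex and weakly lower semicontinuous in $U\in\mathcal A$, because
$\tau k(V)\leq 1$ and~\eqref{e:convex} has these properties. For such a
function, with $\mathcal A$ compact and convex and $\mathcal T_\tau$
convex, Fan's minimax theorem~\cite{fan} states that
$$
\min_{U\in\mathcal A}\sup_{\varphi\in\mathcal T_\tau}J
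=\sup_{\varphi\in\mathcal T_\tau}\min_{U\in\mathcal A}J.
$$
We have shown that the right-hand side is nonpositive.
\end{proof}

\subsection{Passage to the limit}

We now prove Theorem~\ref{t:existence}. Starting from $U^0$, define
$U^n$ from $U^{n-1}$ by Proposition~\ref{l:step}, and put $U_\tau=U^n$ on
$((n-1)\tau,n\tau]$. Taking $\varphi=0$ and using~\eqref{e:coercive}, we
get
$$
E(U^n)\leq E(U^{n-1})+C\tau(1+E(U^n)).
$$
So $E(U_\tau)$ is bounded on bounded time intervals, uniformly for small
$\tau$. Along a sequence $\tau\to 0$, we have weak-$*$ limits
$U_\tau\to U$ in $L^\infty_{\loc}([0,\infty);\mathcal X)$ and
$E(U_\tau)\to\mathcal E$ in $L^\infty_{\loc}([0,\infty))$. By convexity,
$\mathcal E\geq E(U)$ almost everywhere.

Fix a test function $\varphi$ as in~\eqref{e:def} and a nonnegative
$\theta\in C^1_c([0,\infty))$. Put $\varphi^n=\varphi(n\tau)$ and
$G^n=E(U^n)-\langle U^n,\varphi^n\rangle$. For small $\tau$ and $n\tau$ in
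the support of $\theta$, we have $\varphi^n\in\mathcal T_\tau$, and
therefore
$$
G^n-G^{n-1}+\langle U^{n-1},\varphi^n-\varphi^{n-1}\rangle
+\tau a(U^n,\varphi^n)\leq\tau b(\varphi^n).
$$
Multiply by $\theta(n\tau)$ and sum by parts. The energy bound and the
uniform continuity of $\theta'$ and of the first derivatives of $\varphi$
give
$$
\begin{gathered}
-\int\theta'\big(E(U_\tau)-\langle U_\tau,\varphi\rangle\big)\,dt
-\theta(0)G^0+\int\theta\,\langle U_\tau,\partial_t\varphi\rangle\,dt\\
+\int\theta\big[a(U_\tau,\varphi)+k(V)E(U_\tau)\big]\,dt
\leq\int\theta\big[b(\varphi)+k(V)E(U_\tau)\big]\,dt+o(1).
\end{gathered}
$$
Here we have added the same term to both sides. The last integral on the
left is convex and weakly lower semicontinuous in $U_\tau$, for the same
reason as~\eqref{e:convex}. All other terms are affine in
$(U_\tau,E(U_\tau))$. Letting $\tau\to 0$, we obtain~\eqref{e:def}.

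It remains to bound the mass. Let $0\leq\zeta\leq 1$ be a smooth
compactly supported function with $|\nabla\zeta|\leq 1$ and $\zeta=1$ on
$\Gamma$. Apply~\eqref{e:def} to $\varphi=(-\zeta^2,0)$. Since
$|m\cdot\nabla\zeta^2|\leq\rho|v|^2+\rho\zeta^2$, we get
$$
\Big(\mathcal E+\int_\Omega\rho\zeta^2\,dx\Big)'
\leq C\Big(1+\mathcal E+\int_\Omega\rho\zeta^2\,dx\Big),
$$
with $C$ independent of $\zeta$ and initial value at most $E^0+M^0$.
Apply Gronwall's lemma and let $\zeta$ increase to $1$. This shows that
$\int\rho\,dx$ is locally bounded in time, and completes the proof of
Theorem~\ref{t:existence}.

\end{document}
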